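\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}

\begin{document}

\begin{abstract}
We consider the game of cops and robbers in which the robber may traverse $s$ edges in a move, while each cop traverses one. We prove that $O(n^{\frac{s+1}{s+2}}\log^4 n)$ cops win on every connected graph with $n$ vertices. For $s\ge2$ the best previous bound was $n^{1-o(1)}$, and it is known that $\Omega(n^{\frac{s}{s+1}})$ cops can be needed. We show that the latter exponent is the true one for the class of graphs of polylogarithmic diameter, and that it is attained by sparse random graphs. For directed graphs no polynomial saving is possible.
\end{abstract}

\title{Cops and a fast robber in an arbitrary graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

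\maketitle

\section{Introduction}

Fix a positive integer $s$ and a finite connected graph $G$. Several cops are placed on vertices of $G$, after which a robber picks a vertex. In each round, first every cop moves along at most one edge, and then the robber moves along at most $s$ edges, avoiding the vertices occupied by cops. The cops win if one of them reaches the robber. Write $c_s(G)$ for the least number of cops who can force a win, and $c_s(n)$ for its maximum over connected graphs with $n$ vertices.

The case $s=1$ is the classical game. Meyniel conjectured that $c_1(n)=O(\sqrt n)$, see \cite{Fr}. Bollob\'as, Kun and Leader \cite{BKL} proved this up to a logarithmic factor for random graphs, and pointed out that even a bound $n^{1-\varepsilon}$ for all graphs would be a major step. For a long time the record was $n2^{-(1-o(1))\sqrt{\log_2 n}}$ \cite{LP,SS}. Recently Erde \cite{E} proved that $c_1(n)=O(n^{3/4}\log n)$; he reports that Geneson found essentially the same bound independently.

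Faster robbers were introduced by Fomin, Golovach, Kratochv\'{\i}l, Nisse and Suchan \cite{FGKNS}. They are much harder to catch: one cop can no longer guard a shortest path, and for large $s$ even planar grids need unboundedly many cops \cite{BBNS}. Frieze, Krivelevich and Loh \cite{FKL} showed that
\[
c_s(n)\le n\,\alpha^{-(1-o(1))\sqrt{\log_\alpha n}},\qquad \alpha=1+1/s,
\]
and as far as we know this has remained the best bound for $s\ge2$. Mehrabian \cite{M} proposed $c_s(n)=\Theta(n^{s/(s+1)})$ as the analogue of Meyniel's conjecture, and Alon and Mehrabian \cite{AM} proved the lower bound.

Our main aim is to prove a polynomial saving at every speed, with a nearly optimal exponent. Theorem~\ref{main} and \cite{AM} together give
\[
\Omega\big(n^{1-\frac1{s+1}}\big)\le c_s(n)\le O\big(n^{1-\frac1{s+2}}\log^4n\big).
\]
So the exponent is $1-1/s+O(1/s^2)$, although we do not determine it exactly. For $s=1$ the upper bound is smaller than Erde's, but it falls well short of Meyniel's conjecture, and our concern is with $s\ge2$. For graphs of diameter $D$ we also prove the bound $O(n^{s/(s+1)}D^{1/(s+1)}\log^4n)$. Thus Mehrabian's formula is correct up to a polylogarithmic factor, as an upper bound, whenever $D$ is polylogarithmic.

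The framework comes from \cite{E}. There one cop plays against a random robber, walks backwards along a guess of the robber's future route, and pays for the information that the robber reveals on the way. That cop fixes the time of the meeting in advance. At speed $s$ such a strategy leads to about $Dn^{s/(s+1)}$ cops, and so to the exponent $1-1/(2s+2)$. We add two ideas. First, our cop aims at a random point of the route and remembers only the vertex he is on, not when the robber is due there. This multiplies his chances by about $D^{s/(s+1)}$, provided the route rarely repeats a vertex. Second, he follows the route with its loops erased. Time that the robber spends in loops is then time in which he makes no progress, and this pays for the loops.

Section 2 contains the general strategies for both sides, and Section 3 the upper bounds. In Section 4 we show that sparse random graphs need $n^{s/(s+1)+o(1)}$ cops, which extends the main result of \cite{BKL} to every speed. In Section 5 we show that walking backwards is essential: in a strongly connected digraph, a robber of speed $2$ can escape $\Omega(n/\log^2n)$ cops. Section 6 lists some open questions.

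\section{Strategies}

Throughout, $s$ is fixed, $\kappa=s/(s+1)$, and $n$ is large. Logarithms are natural, and implied constants depend only on $s$.

\subsection{The robber's strategy}

If some number of cops can win, they can win from any starting position, by first walking to the vertices they prefer. So in a lower bound we may choose where everybody starts. The following argument adapts the weighted count of non-backtracking walks in \cite{BKL} to speed $s$.

\begin{theorem}\label{robber}
Let $\delta\ge4$ and $\Lambda\ge2s+2$ be integers. Let $G$ be connected, with minimum degree at least $\delta+1$ and diameter at least $\Lambda+2$. Suppose that any two vertices, possibly equal, are joined by at most $M$ non-backtracking walks of length at most $\Lambda$. Then
\[
c_s(G)>\frac{\delta^{\kappa\Lambda-2s}}{6M(\Lambda+1)}.
\]
\end{theorem}

\begin{proof}
Put $\gamma=1+1/\Lambda$ and $\varphi=\gamma\delta^{-\kappa}\le1$. Suppose that the number $k$ of cops is at most the stated bound. As $\gamma^\Lambda<3$, we have $2kM(\Lambda+1)\varphi^{\Lambda-s-1}\le\varphi^{s+1}$.

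The robber always takes $s$ steps and never backtracks. A \emph{threat} is a cop together with a non-backtracking walk $\omega$ from the robber to that cop, where $|\omega|\le\Lambda$ and $\omega$ does not begin with the edge the robber used last. Its weight is $\varphi^{|\omega|}$. Let $W$ be the total weight at the robber's turn. We show that he can maintain $W<\varphi^{s+1}$. If all cops start at distance $\Lambda+2$ from him, then $W=0$ at his first turn.

Suppose that $W<\varphi^{s+1}$, so that every threat has length more than $s+1$. Then each non-backtracking continuation of length $s$ is free of cops, and ends at a vertex adjacent to no cop. A random continuation is the initial segment of a given threat with probability at most $\delta^{-s}$. The robber picks one for which these threats have total weight at most $\delta^{-s}W$. After his move, each threat of length at most $\Lambda-s$ is the remainder of one of them. So the total weight becomes
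\[
W_1\le\varphi^{-s}\delta^{-s}W+kM\varphi^{\Lambda-s}.
\]

Now let a cop move from $x$ to $x'$, and consider a new threat of length less than $\Lambda$ ending at $x'$. Delete its last step if this comes from $x$, and otherwise append a step to $x$. This gives an injection into the old threats of that cop, and changes lengths by one. Hence the next value of $W$ is at most
\[
\frac{W_1}{\varphi}+kM\varphi^\Lambda
\le\frac{W}{\gamma^{s+1}}+2kM\varphi^{\Lambda-s-1}
\le\frac{\Lambda W+\varphi^{s+1}}{\Lambda+1}<\varphi^{s+1}.\qedhere
\]
\end{proof}

\subsection{The cops' strategy}

A \emph{trajectory} of $T$ rounds is a sequence of vertices $y_0,\dots,y_{sT}$ in which consecutive terms are equal or adjacent. In round $t$ the robber walks from $y_{s(t-1)}$ to $y_{st}$. A cop \emph{intercepts} the trajectory if, for some $t\le T$, his position after his move in round $t$ is one of $y_{s(t-1)},\dots,y_{st}$. A robber who survives $T$ rounds follows a trajectory that no cop intercepts.

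The next two lemmas are general forms of steps in \cite{E}.

\begin{lemma}\label{greedy}
Let $G$ have at most $n$ vertices. Suppose that for every probability distribution on trajectories of $T$ rounds, one cop has a randomised strategy that intercepts with probability at least $q$. Then $c_s(G)=O(q^{-1}T\log n)$.
\end{lemma}

\begin{proof}
Apply the hypothesis to the uniform distribution on a set of trajectories, and fix the cop's random choices. We get a deterministic strategy that intercepts at least a proportion $q$ of the set. Repeat with the trajectories that remain. There are at most $n^{sT+1}$ to begin with, so $O(q^{-1}T\log n)$ cops intercept them all.
\end{proof}

It is easy to catch a robber whose future is known. We shall describe a \emph{guide} who knows it, and have a real cop imitate him. Fix a random trajectory. Let $Y_t$ be the robber's walk in round $t$, and let $Y_0$ consist of $y_0$ and possibly some independent random variables known to the cop. Write $\Pb_t$ and $\E_t$ for conditioning on $Y_{\le t}=(Y_0,\dots,Y_t)$.

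A guide is a sequence of random states $X_1,\dots,X_T$ from a finite set, which may depend on the whole trajectory and on further randomness. His \emph{imitator} samples $X'_1$ from $\Pb_0(X_1\in\cdot)$. After round $t$, if $X'_t=x$, he samples $X'_{t+1}$ from $\Pb_t(X_{t+1}\in\cdot\mid X_t=x)$, using fresh randomness. If this conditioning event has probability zero, he keeps his state.

With $\eta(a)=-a\log a$, define the \emph{cost} of the guide to be
\begin{equation}\label{cost}
\mathcal C=\sum_{t=1}^T\sum_x\E\big[\eta(\Pb_{t-1}(X_t=x))-\eta(\Pb_t(X_t=x))\big].
\end{equation}
Every term is non-negative, since $\eta$ is concave. The inner sum is the conditional mutual information $I(X_t;Y_t\mid Y_{\le t-1})$. We refer to \cite{CT} for the basic properties of information and of the relative entropy $\mathrm{KL}$.

\begin{lemma}\label{imitate}
If $(Y_{\le T},X_T)$ lies in a set $\mathcal E$ with probability $a>0$, then $(Y_{\le T},X'_T)$ lies in $\mathcal E$ with probability at least $\exp(-(\mathcal C+\log2)/a)$.
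\end{lemma}

\begin{proof}
Let $d_t$ be the relative entropy of the law of $(Y_{\le t},X_t)$ with respect to that of $(Y_{\le t},X'_t)$. Define $d_t^-$ in the same way with $Y_{\le t-1}$ in place of $Y_{\le t}$. Then $d_1^-=0$. Guide and imitator use the same transition kernel, so $d_{t+1}^-\le d_t$ by the data processing inequality. Given $Y_{\le t-1}$, the state $X'_t$ is independent of $Y_t$, and therefore
\[
d_t=d_t^-+I(X_t;Y_t\mid Y_{\le t-1}).
\]
Hence $d_T\le\mathcal C$. If $q$ is the probability in question, data processing also gives
\[
d_T\ge a\log\frac aq+(1-a)\log\frac{1-a}{1-q}\ge a\log\frac1q-\log2.\qedhere
\]
\end{proof}

\section{General graphs}

We first erase the loops of a trajectory, in the manner of Lawler \cite{L}, but separately in each of several time intervals. Let $T=JD$, and divide the rounds into $J$ \emph{blocks} of $D$ rounds. In each block we select a path as follows. Begin at the first vertex of the block. Let $j$ be the last time in the block at which the robber is at the current vertex. If $j$ is the end of the block, stop. Otherwise select the step from $y_j$ to $y_{j+1}$ and continue from $y_{j+1}$. The resulting path has distinct vertices and ends at the last vertex of the block.

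These paths join up to form a walk $v_0=y_0,v_1,\dots,v_R$, the \emph{skeleton}. Let $U_t$ be the number of steps selected in the first $t$ rounds, and put $u_b=U_{bD}$. A round is \emph{stalled} if none of its steps is selected. The following properties are immediate.

\begin{enumerate}
\item[(S1)] The number $u_b$ is determined by the first $b$ blocks.
\item[(S2)] Each vertex occurs at most $J$ times among $v_1,\dots,v_R$.
\item[(S3)] If $U_{t-1}<u\le U_t$, then $v_u\in\{y_{s(t-1)+1},\dots,y_{st}\}$.
\item[(S4)] If round $t$ is in block $b$, then $v_{U_t}$ occurs among $y_{s(b-1)D},\dots,y_{st}$, and also among $y_{st},\dots,y_{sbD}$.
\end{enumerate}

For (S4), note that the next selected step of the block leaves $v_{U_t}$ after round $t$. If there is no such step, then $v_{U_t}=y_{sbD}$.

For $t>T$ we put $U_t=R$ and call round $t$ stalled. For $u>R$ we put $v_u=y_{sT}^*$, where $x^*$ is a formal copy of the vertex $x$. A cop sent to $x^*$ goes to $x$.

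\begin{theorem}\label{one}
Let $G$ be a connected graph with at most $n$ vertices and diameter at most $D$, where $D$ is an integer with $1\le D\le n^{1/(s+2)}$. Put $\ell=\lceil\log n\rceil$ and $T=4s\ell^2D$. Against any random trajectory of $T$ rounds, one cop can intercept with probability $\Omega((D/n\ell)^\kappa)$.
\end{theorem}

\begin{proof}
Put $J=4s\ell^2$, $N=sD\ell$ and $\lambda=1-1/N$, and let
\[
L=\log(N/J)-1,\qquad A=\log(2n)-L=\log(8en\ell/D).
\]
Since $n/D\ge D^{s+1}$, we have
\begin{equation}\label{params}
\log D\le\kappa A,\qquad A=O(\ell),\qquad\lambda^{-(s+2)D}=1+O(1/\ell).
\end{equation}
It suffices to intercept with probability $\Omega(e^{-\kappa A})$.

Let $K_0,\dots,K_{\ell-1}$ be independent of each other and of the trajectory, each taking the value $u\ge1$ with probability $(1-\lambda)\lambda^{u-1}$. Let $h_b$ be the entropy of the conditional law of $v_{u_b+K}$ given the trajectory up to the end of block $b$, where $K$ is a fresh variable with this distribution. Thus $h_b$ is a function of that part of the trajectory, and $0\le h_b\le\log(2n)$. Put $\tau_0=0$, and let $\tau_{i+1}$ be the least $b>\tau_i$ with
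\[
(u_b-u_{\tau_i})+(b-\tau_i)D\ge K_i.
\]
The numbers $\E(h_{\tau_i}-h_{\tau_{i+1}})$, for $0\le i<\ell$, add up to at most $\log(2n)\le2\ell$. So we can fix $i<\ell$ with
\begin{equation}\label{drop}
\E(h_{\tau_i}-h_{\tau_{i+1}})\le2.
\end{equation}
We include $K_0,\dots,K_{i-1}$ in $Y_0$. By (S1), the cop then knows at the end of each block $b$ whether $b=\tau_i$.

\medskip
\noindent{\bf The guide.}
During the first $\tau_i$ blocks the guide is in a waiting state, which contributes nothing to \eqref{cost}. To describe the rest, renumber the rounds, the blocks and the skeleton so that block $\tau_i$ ends at time $0$, with $u_0=0$. Write $K=K_i$, write $\tau$ for $\tau_{i+1}$ in the new numbering, and put $c_t=\max(0,t-D)$.

The guide is \emph{free} in round $t\ge1$ if $K-c_t>U_{t-1}$, and his state is then $X_t=v_{K-c_t}$. So he is assigned to $v_K$ for one block, and after that he walks backwards along the skeleton. If he is free in round $t$ but not in round $t+1$, we say that he \emph{stops} in round $t$. There are two ways in which this can happen.
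\begin{itemize}
\item If $K-c_t\le U_t$, the robber passes through his vertex in round $t$, by (S3). From round $t+1$ on, his state is $(t,\mathrm{hit})$.
\item Otherwise $K-c_{t+1}=U_t$. He steps to $x=v_{U_t}$ and stays there. From round $t+1$ on, his state is $(t,x)$.
\end{itemize}
We call states of these two kinds \emph{final}.

A real cop can follow the imitator's states. He uses rounds $1,\dots,D$ to walk to the vertex $X'_1$; during these rounds the state either stays the same or becomes final. Afterwards each transition of positive probability moves him along at most one edge.

Let $\mathcal E$ be the event that the last state is $(t,\mathrm{hit})$ with $t\ge D$, or is $(t,x)$ where $x=y_j$ for some $j\ge st$. If $\mathcal E$ holds for the imitator, the cop intercepts. This is clear for $(t,x)$. The state $(t,\mathrm{hit})$ can be entered only from a vertex on the robber's walk in round $t$, and the cop is at that vertex since $t\ge D$.

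By (S4), $\mathcal E$ holds for the guide unless he stops before round $D$, or is not in a final state by the last round. The first requires $K\le sD$, which has probability at most $sD/N=1/\ell$. In the original numbering he stops by round $\sum_{j\le i}(K_j+D)$. Each $K_j$ has mean $N$ and variance at most $N^2$. So by Chebyshev's inequality this sum is at most $3\ell N<T$ with probability at least $1-1/\ell$. Therefore
\begin{equation}\label{success}
\Pb(\mathcal E)\ge1-2/\ell.
\end{equation}

\medskip
We now bound the cost, conditionally on everything known at the new time $0$. Let $r_b=u_b-u_{b-1}$, and let $z_b$ be the number of stalled rounds in block $b$. Then
\begin{equation}\label{speed}
r_b/s+z_b\le D.
\end{equation}
Put $\rho=\lambda^D$ and
\[
m_b=(1-\lambda)\rho^{b-1}\lambda^{u_{b-1}},\qquad
q_b=\rho^{b-1}\lambda^{u_{b-1}}-\rho^b\lambda^{u_b}.
\]
Here $m_b$ is known at the start of block $b$, and $q_b$ is the probability that $\tau=b$ given the whole trajectory. Since $\sum_bq_b=1$ and $q_b\ge m_b(r_b+D)\lambda^{(s+1)D}$, we have
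\begin{equation}\label{mass}
\sum_{b\ge1}m_b(r_b+D)\le\lambda^{-(s+1)D}.
\end{equation}

\medskip
\noindent{\bf The cost of the free states.}
For a measure $\mu$ on the vertices and their copies, write $\Psi(\mu)=\sum_x\eta(\mu(x))$. Define
\[
g_t(x)=\sum_{u>U_t,\ v_u=x}(1-\lambda)\lambda^{u-1}.
\]
This measure depends on the whole trajectory and has total mass $\lambda^{U_t}$. Given the trajectory, the guide is free at $x$ in round $t$ with probability $\lambda^{c_t}g_{t-1}(x)$. As $\eta(aa')=a\eta(a')+a'\eta(a)$, the free states contribute $\lambda^{c_t}\Delta_t$ to the cost in round $t$, where
\[
\Delta_t=\E\big[\Psi(\E_{t-1}g_{t-1})-\Psi(\E_tg_{t-1})\big]\ge0.
\]
The difference $g_{t-1}-g_t$ is non-negative and is supported on unstarred vertices. At such vertices $g_{t-1}\le J/N$, by (S2). Since $\eta'\ge L$ on $(0,J/N]$, we get
\[
\Psi(\E_tg_{t-1})\ge\Psi(\E_tg_t)+L\,\E_t\big(\lambda^{U_{t-1}}-\lambda^{U_t}\big).
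\]
Put $\Psi_b=\Psi(\E_{bD}\,g_{bD})$. Summing over the rounds of block $b$ gives
\[
0\le\sum_{t=(b-1)D+1}^{bD}\Delta_t\le\E\big[\Psi_{b-1}-\Psi_b-L(\lambda^{u_{b-1}}-\lambda^{u_b})\big].
\]
By (S1) and the memorylessness of the geometric distribution,
\[
\Psi_b=\lambda^{u_b}h_b+\eta(\lambda^{u_b})\ge\lambda^{u_b}h_b,\qquad\Psi_0=h_0.
\]
Write $q_b=\alpha_b+\beta_b$, where
\[
\alpha_b=\rho^{b-1}(\lambda^{u_{b-1}}-\lambda^{u_b})\le m_br_b,\qquad
\beta_b=\rho^{b-1}(1-\rho)\lambda^{u_b}.
\]
In block $b$ we have $\lambda^{c_t}\le\rho^{b-2}$. Summation by parts now shows that the total cost $\mathcal C_{\rm free}$ of the free states satisfies
\begin{align}
\rho\,\mathcal C_{\rm free}
&\le h_0-\E\sum_b\beta_bh_b-L\,\E\sum_b\alpha_b\notag\\
&=h_0-\E h_\tau+\E\sum_b\alpha_b(h_b-L)\notag\\
&\le h_0-\E h_\tau+A\,\E\sum_bm_br_b.\label{free}
\end{align}

\medskip
\noindent{\bf The cost of the final states.}
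Fix a round $t$ in block $b$. If the guide stops in round $t$, then $K>U_{t-1}+c_t\ge u_{b-1}+(b-2)D$. Each such value of $K$ has probability at most $m'=m_b/\rho$.

Let $\xi$ be a final state belonging to round $t$. Let $w_\xi$ be the probability that the guide enters it, given the whole trajectory, and let $\bar w_\xi=\E_tw_\xi$. The guide never leaves $\xi$, so its contributions to \eqref{cost} telescope to
\[
\E\big[\eta(\bar w_\xi)-\eta(w_\xi)\big]=\E\big[w_\xi\log(w_\xi/\bar w_\xi)\big].
\]
If $w_\xi\le a$, where $a$ is known at the end of round $t$, this is at most $\E[\bar w_\xi\log(a/\bar w_\xi)]$, which is at most $\E a$.

Given the trajectory, at most $s$ values of $K$ lead to $(t,\mathrm{hit})$, and at most one leads to a state $(t,x)$. So $(t,\mathrm{hit})$ and the states $(t,x)$ with $x\in\{y_{s(t-1)+1},\dots,y_{st}\}$ together contribute at most $2s\,\E m'$.

By (S3), any other state $(t,x)$ can occur only if round $t$ is stalled. So the sum $\bar w$ of $\bar w_\xi$ over these states is at most $m'\,\Pb_t(t\text{ is stalled})$. By (S4), the vertex $x$ lies in a set of size at most $2sD$ which is known at the end of round $t$. By concavity of $\eta$, summing over these states gives
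\[
\sum_\xi\bar w_\xi\log\frac{m'}{\bar w_\xi}
\le\bar w\log(2sD)+\bar w\log\frac{m'}{\bar w}
\le\bar w\log(2sD)+m'.
\]
We now sum over $t$. As $\sum_bm_bD=O(1)$ by \eqref{mass}, the total cost of the final states satisfies
\begin{equation}\label{final}
\rho\,\mathcal C_{\rm final}\le(\log D)\,\E\sum_bm_bz_b+O(1).
\end{equation}

\medskip
\noindent{\bf The total cost.}
By \eqref{params} and \eqref{speed},
\[
Ar_b+z_b\log D\le\kappa A\,(r_b+r_b/s+z_b)\le\kappa A\,(r_b+D).
\]
Adding \eqref{free} and \eqref{final}, and using \eqref{mass} and \eqref{params}, we find that the conditional cost is at most $\kappa A+h_0-\E h_\tau+O(1)$. Now average over the history up to the end of block $\tau_i$. By \eqref{drop} we obtain $\mathcal C\le\kappa A+O(1)$. Lemma~\ref{imitate} and \eqref{success} show that the cop intercepts with probability at least
\[
\exp\Big(-\frac{\kappa A+O(1)}{1-2/\ell}\Big)=\Omega(e^{-\kappa A}).\qedhere
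\]
\end{proof}

Since a fast robber cannot be kept off a shortest path by one cop, we reduce the diameter with stationary cops. We use the standard ball-growing argument \cite{A}; a similar use of stationary cops appears in \cite{FKL}.

\begin{lemma}\label{balls}
Let $G$ have $n$ vertices and let $D\ge2\log n$ be an integer. There is a set $S$ of at most $4n(\log n)/D$ vertices such that every component of $G-S$ has diameter at most $D$.
\end{lemma}

\begin{proof}
Put $r_0=\lceil D/2\rceil$. Pick a vertex, and let $B_r$ be the ball of radius $r$ around it. For some $r<r_0$ we have $|B_{r+1}|\le n^{1/r_0}|B_r|$, since otherwise $|B_{r_0}|>n$. Then
\[
|B_{r+1}\setminus B_r|\le(n^{1/r_0}-1)|B_r|\le\frac{4\log n}{D}|B_r|.
\]
Put $B_{r+1}\setminus B_r$ into $S$, delete $B_{r+1}$, and repeat in the remaining graph. The components of $G-S$ are the balls $B_r$ so obtained. They are disjoint and have diameter at most $2r\le D$.
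\end{proof}

\begin{theorem}\label{main}
Every connected graph $G$ on $n$ vertices satisfies
\[
c_s(G)=O\big(n^{\frac{s+1}{s+2}}\log^4n\big).
\]
If $G$ has diameter $D$, then also $c_s(G)=O\big(n^{\frac s{s+1}}D^{\frac1{s+1}}\log^4n\big)$.
\end{theorem}

\begin{proof}
Put $D_0=\lfloor n^{1/(s+2)}\rfloor$. Let $H$ be a connected graph with at most $n$ vertices and diameter at most $D$, where $1\le D\le D_0$. Theorem~\ref{one} and Lemma~\ref{greedy} give
\begin{equation}\label{diam}
c_s(H)=O\big(D\ell^3(n\ell/D)^\kappa\big)=O\big(n^\kappa D^{1-\kappa}\log^4n\big).
\end{equation}
For the first assertion, apply Lemma~\ref{balls} with $D_0$, and leave a cop on each vertex of $S$. The robber is confined to one component $H$ of $G-S$. A further $c_s(H)$ cops walk there and catch him. Both $|S|$ and the bound \eqref{diam} are $O(n^{(s+1)/(s+2)}\log^4n)$.

The second assertion is \eqref{diam} when $D\le D_0$, and follows from the first when $D>D_0$.
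\end{proof}

\section{Random graphs}

Let $G=G(n,p)$ and $d=pn$. To apply Theorem~\ref{robber} we need to count short walks. An estimate of this kind is proved in \cite{BKL}; the weaker form we need has a short proof.

\begin{lemma}\label{walks}
Fix $0<\varepsilon<1$, let $d\to\infty$, and put $\Lambda=\lfloor(1-\varepsilon)\log n/\log d\rfloor$. With high probability, any two vertices, possibly equal, are joined by at most $n^{o(1)}$ non-backtracking walks of length at most $\Lambda$.
\end{lemma}

\begin{proof}
Let $H$ be the union of all such walks from $x$ to $y$. We can build $H$ from $\{x,y\}$ by tracing the walks one at a time. Whenever a walk takes a new edge, follow it until it reaches a vertex seen before. This adds an \emph{ear}, with $j\le\Lambda$ new edges and $j-1$ new vertices.

Put $r=\lceil3/\varepsilon\rceil$. We have $n^{j-1}p^j\le n^{-\varepsilon}$ for $j\le\Lambda$. So the expected number of subgraphs built from one or two vertices by adding $r$ ears is at most
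\[
n^2\big(\Lambda(r\Lambda+2)^2n^{-\varepsilon}\big)^r=o(1).
\]
Thus, with high probability, every such $H$ consists of a spanning tree and at most $r$ further edges. A non-backtracking walk from $x$ to $y$ in $H$ is determined by the sequence of oriented non-tree edges that it uses. So there are at most $(2r+1)^\Lambda=n^{o(1)}$ such walks of length at most $\Lambda$.
\end{proof}

\begin{theorem}\label{random}
If $pn\ge2\log n$, then $c_s(G(n,p))=O(n^{s/(s+1)}\log^5n)$ with high probability. If moreover $pn=n^{o(1)}$, then with high probability
\[
c_s(G(n,p))=n^{\frac s{s+1}+o(1)}.
\]
\end{theorem}

\begin{proof}
For $d\ge2\log n$ the graph is, with high probability, connected with diameter $O(\log n)$, see \cite{CL}. The upper bound follows from Theorem~\ref{main}.

Now let $d=n^{o(1)}$, fix $\varepsilon$, and take $\Lambda$ as in Lemma~\ref{walks}. Then $\Lambda\to\infty$ and $\Lambda=o(\log n)$. By Chernoff's inequality, with high probability all degrees lie between $d/10$ and $3d$. Since $(3d)^{\Lambda+2}=n^{1-\varepsilon+o(1)}$, the diameter is at least $\Lambda+2$. Theorem~\ref{robber}, with $\delta=\lfloor d/10\rfloor-1$ and $M=n^{o(1)}$, gives $c_s(G)\ge n^{\kappa(1-\varepsilon)-o(1)}$. As $\varepsilon$ was arbitrary, the result follows.
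\end{proof}

\section{Directed graphs}

In a digraph, all players must follow the directions of the edges. The \emph{de Bruijn digraph} has as its vertices the $n=2^m$ binary words of length $m$, and a step deletes the first letter and appends a letter. It has out-degree $2$ and diameter $m$.

\begin{theorem}\label{directed}
For $s\ge2$ and $m\ge3$, more than $n/(100m^2)$ cops are needed on the de Bruijn digraph.
\end{theorem}

\begin{proof}
Let there be $k\le n/(100m^2)$ cops. The robber appends two letters in every round. A \emph{threat} is a cop together with integers $j,b$ satisfying $1\le b\le m-1$ and $b/2\le j\le b$, such that the last $m-1-b$ letters of the robber's word appear in the cop's word immediately before its last $j$ letters. Its weight is $\varphi^b$, where $\varphi=(1+1/m)/2$. Note that $\varphi^{m-2}\le4e/n$.

Let $W$ be the total weight at the robber's turn. We show that he can maintain $W<1/4$. Start the cops at $00\dots0$ and the robber at $11\dots1$. At his first turn all threats have $b=m-1$, so $W\le4ekm/n<1/4$.

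Suppose that $W<1/4$, so that no threat has $b\le2$. Whichever letters the robber appends, neither of his next two words shares its last $m-1$ letters with a cop. So his move is legal, and no cop can reach him in the next move.

Every threat has $j\ge2$. Say that it \emph{survives} if the robber's two letters are the first two of the cop's last $j$ letters. He chooses them so that the surviving threats have weight at most $W/4$. Now let a cop append $a\in\{0,1\}$ letters. Each of his new threats $(j',b')$ with $b'\le m-3$ comes from the surviving threat $(j'+2-a,\,b'+2)$. He has at most $2m$ other threats, each of weight at most $\varphi^{m-2}$. So the next value of $W$ is at most
\[
\frac{W}{4\varphi^2}+\frac{8ekm}{n}\le\Big(1-\frac1m\Big)W+\frac{22}{100m}<\frac14.\qedhere
\]
\end{proof}

\section{Open questions}

The main problem left open is to close the gap between the two exponents.

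{\bf Question 1.} Does $\log c_s(n)/\log n$ converge, and where in the interval $[\frac s{s+1},\frac{s+1}{s+2}]$ is its limit?

By Theorem~\ref{main}, graphs that beat the lower exponent must have polynomially large diameter. Our two groups of cops are of about equal size at diameter $n^{1/(s+2)}$. So graphs whose balls of radius $r$ have about $r^{s+2}$ vertices are a natural test case.

For small diameter only logarithmic factors remain.

{\bf Question 2.} Is $c_s(G)=O(n^{s/(s+1)})$ for graphs of bounded diameter?

Finally, Theorem~\ref{random} gives only an upper bound for denser random graphs.

{\bf Question 3.} For $s\ge2$ and $pn=n^{a}$ with $0<a<1$, what is the exponent of $c_s(G(n,p))$ as a function of $a$?

\end{document}
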